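\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}
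\newcommand{\wt}{\operatorname{wt}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dlog}{\operatorname{dlog}}

\begin{document}

\title{Finiteness of 3-Sasakian structures in dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A Riemannian manifold is 3-Sasakian if its metric cone is hyperk\"ahler. Such manifolds are Einstein, and in dimension seven there are many of them: the Eschenburg spaces $E_{a,b,c}$ of \cite{BGM}, the toric examples of \cite{BGMR} with arbitrary second Betti number, and the cohomogeneity one manifolds $P_k$ and $Q_k$ of \cite{GWZ}. No classification is known. In this article we study how many 3-Sasakian metrics can share the same topology.

Pedersen and Poon \cite{PP} showed that 3-Sasakian structures on closed manifolds are rigid. Boyer and Galicki \cite[Question 9.9]{BG} asked whether a manifold can carry more than one, and Chinburg, Escher and Ziller \cite{CEZ} found a 7-manifold which carries two. Rigidity does not exclude an infinite sequence of such metrics with volume tending to zero. Among Einstein metrics these sequences do exist \cite{WZ}, and $S^7$ carries infinitely many Sasaki-Einstein metrics \cite{BGK}. For 3-Sasakian metrics we show that a single cohomological invariant determines the geometry up to finitely many possibilities.

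\begin{main}\label{A}
For each integer $r\ge 1$ there are, up to isometry, only finitely many closed simply connected $3$-Sasakian $7$-manifolds $S$ with $r\cdot H^4(S;\Z)=0$.
\end{main}

Every such $S$ has $b_3=0$ by \cite{GS}, so $H^4(S;\Z)$ is finite and $S$ occurs for some $r$. No assumption is made on symmetry, curvature, volume or Betti numbers. Thus the exponent of $H^4$ bounds $b_2$ from above and the volume from below. Passing to universal covers we obtain:

\begin{main}\label{B}
A closed $7$-manifold admits only finitely many $3$-Sasakian metrics up to isometry. More generally, each homotopy type contains only finitely many closed $3$-Sasakian $7$-manifolds.
\end{main}

Earlier finiteness results concern special families or assume a geometric bound. In \cite{CEZ} it is shown that there are finitely many positively curved Eschenburg spaces, and hence finitely many $E_{a,b,c}$, with $H^4$ of given order. Hepworth's formula for $|H^4|$ in \cite{H} gives the same conclusion for the examples of \cite{BGMR}. LeBrun and Salamon \cite{LS} proved finiteness in each dimension in the regular case, where the quaternionic K\"ahler quotient is a manifold. Namikawa \cite{N} proved finiteness for conical symplectic varieties with generators of bounded weight, and Xu and Zhuang \cite{XZ} proved boundedness of K-semistable Fano cones with volume bounded below. What remains is to show that bounded topology prevents collapse.

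We describe collapse algebraically. By the theorems of Namikawa and Birkar \cite{B2}, the twistor spaces of an infinite sequence of 3-Sasakian manifolds have divisors whose log discrepancy tends to zero. We observe that the contact structure is logarithmic along such a divisor, and deduce that the cone is fibered by algebraic tori. One consequence does not involve the topology at all.

\begin{main}\label{C}
There is a universal bound such that, with finitely many exceptions, the cone over a closed simply connected $3$-Sasakian $7$-manifold carries two algebraically independent, Poisson commuting, homogeneous holomorphic functions whose degrees do not exceed this bound.
\end{main}

To prove Theorem \ref{A} we use these functions to cut out curves of very small degree in the twistor space. The way these curves link with the singular $\SU(2)$-orbits restricts the isotropy weights, and eventually forces equality in Bishop's volume comparison. The torus fibration was suggested by the birational model $(\mathfrak t\times T^\vee)/W$ of a Coulomb branch \cite{BFN}. Logarithmic contact structures on smooth pairs are studied in \cite{L}. We use no results from these two papers.

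\section{3-Sasakian cones}

Unless stated otherwise, $S$ is a closed simply connected 3-Sasakian 7-manifold. We begin with some standard facts, see \cite{BG}. The Reeb fields generate an effective, almost free action of $G=\SU(2)$ or $G=\SO(3)$, whose generic orbit is free. We put $e=2$ in the first case and $e=1$ in the second. Let $U\subset G$ be the circle generated by the first Reeb field. Then $O=S/G$ is a self-dual Einstein orbifold, with the same Einstein constant as $S^4=S^7/\SU(2)$, and the twistor space $Z=S/U$ is a K\"ahler-Einstein Fano orbifold.

The cone over $S$, with its vertex $0$, is a normal affine variety $X=\Spec R$. We denote its function field by $K$. The action of $U$ defines a grading with $R_n=H^0(Z,nH)$, where $H$ is an ample $\Q$-Cartier Weil divisor. The holomorphic symplectic form $\omega$ has weight $e$. Its contraction with $1/e$ times the Euler field is a form $\theta$ with $d\theta=\omega$. It defines a contact structure on $Z$, and $-K_Z=2eH$. We write $\cX_f$ for the Hamiltonian vector field of $f$, and set
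$$v=H^3.$$

Each $G$-orbit gives an orbifold immersion $\PP^1=U\backslash G\to Z$, called a twistor line. It is transverse to the contact distribution, its normal bundle is $\cN=\cO(1)\oplus\cO(1)$, and $H$ has degree $2/e$ on it. An element of $N(U)\setminus U$ acts antiholomorphically on $X$. It induces an involution $z\mapsto\bar z$ of $Z$, and the antipodal map on $U\backslash G$.

For $z\in Z$ let $\Gamma_z\subset G$ be the stabilizer of a point over $z$, and let $m(z)=|\Gamma_z\cap U|$. The volume of $O$ is proportional to $(-K_Z)^3$, so that $\operatorname{vol}O/\operatorname{vol}S^4=e^3v/8$. Bishop's inequality for orbifolds \cite{Bo} therefore reads
\begin{equation}\label{bishop}
e^3v\le 8/|\Gamma_z| .
\end{equation}
If equality holds, then $O$ has constant curvature. In that case the cone is flat, $S=S^7$, and $G$ acts freely.

\begin{lemma}\label{chart}
Let $z\in Z$ and $m=m(z)$. Over a neighborhood of $z$, the cone $X\setminus 0$ is isomorphic to $(\C^*\times V)/\Z_m$ with $0\in V\subset\C^3$. There are coordinates $y$ on $\C^*$ and $x,p,s$ on $V$ such that $U$ acts only on $y$, with weight one, $\Z_m$ acts on $(y,x,p,s)$ with weights $(-1,e,w,e-w)$ for some $w$, the twistor line is $p=s=0$, and
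$$\theta=y^e(dx+p\,ds).$$
\end{lemma}

\begin{proof}
The slice theorem gives $\theta=y^e\theta_0$, where $\theta_0$ is a contact form on $V$ of $\Z_m$-weight $e$. After multiplying $y$ by an invariant unit, we can assume that the Reeb field of $\theta_0$ is tangent to the twistor line. On an invariant transversal choose eigenfunctions $p,s$ with $d\theta_0=dp\wedge ds$, and extend them to be constant along the Reeb field. Then $\theta_0-p\,ds=dx$.
\end{proof}

We call this a chart of type $(m,w)$. Conjugation transforms it into a chart of the same type at $\bar z$. Notice that no nontrivial element of $\Z_m$ fixes a divisor in $V$. For $f\in R_n$ we write $f=y^nf_V(x,p,s)$.

If $\nu$ is a divisorial valuation and $\eta$ a rational differential form, $\nu(\eta)$ denotes the order of $\eta$ as a section of the sheaf of \emph{logarithmic} forms along the divisor. We say that $\eta$ is logarithmic along $\nu$ if $\nu(\eta)\ge0$. These notions are compatible with finite field extensions. The log discrepancy of a prime divisor $E$ over $Z$ is denoted by $a(E)$.

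To a chart we associate the lattice
$$\Lambda_z=\Z^2+\Z\cdot\tfrac1m(1,w),\qquad \Lambda_z^*=\{(i,j)\in\Z^2\mid i+jw\equiv0 \bmod m\}.$$
Let $(b,\alpha)\in\Lambda_z$ be primitive, with $0<b<\frac14$, $\alpha\ge0$ and $\beta:=eb-\alpha\ge0$. Giving $(y,x,p,s)$ the weights $(-b,eb,\alpha,\beta)$ defines a $\C^*$-invariant divisorial valuation $c$ of $K$ with value group $\Z$. We call $c$ a \emph{short valuation} at $z$ of \emph{length} $b$. Its restriction to $\C(Z)$ is a multiple of $\ord_{E_c}$, for a divisor $E_c$ with $a(E_c)\le 2eb<1$. The center of $E_c$ is $z$ if $\alpha\beta\neq0$. Otherwise it is a curve, given locally by the $p$-axis or the $s$-axis, and fixed by an element of order at least $1/b$. Conjugation gives a short valuation $\bar c$ at $\bar z$ with the same weights.

Clearly $c(f)\ge-nb$ for $f\in R_n$. Since
$$\theta=y^ex\dlog x+y^eps\dlog s\quad\text{and}\quad c(y^ex)=c(y^eps)=0,$$
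the forms $\theta$ and $\omega$ are logarithmic along $c$. Furthermore $c(\omega^2)=0$, so $\omega$ is nondegenerate as a logarithmic form. The residue of $\theta$ along $c$ is
\begin{equation}\label{residue}
\rho_c=y^e(eb\,x+\beta\,ps).
\end{equation}

\begin{lemma}\label{exist}
Let $E$ be a divisor over $Z$ with $a(E)<\frac12$, and let $z$ be a point of its center. Then $E=E_c$ for a short valuation $c$ at $z$ of length at most $a(E)/2$.
\end{lemma}

\begin{proof}
The log discrepancy of $E$ with respect to $V/\Z_m$ and its toric boundary is a nonnegative integer which is at most $a(E)$. Hence it is zero, and $E$ is monomial. Its weights $(a_1,a_2,a_3)$ lie in $\Z^3+\Z\cdot\frac1m(e,w,e-w)$, are nonnegative, and have sum $a(E)$. Since $a_1-a_2-a_3$ is an integer, $a_1=a_2+a_3=a(E)/2$. Now $(a_1,ea_2)\in\Lambda_z$, and we take the primitive vector on this ray.
\end{proof}

\begin{lemma}\label{opposite}
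If $c$ is a short valuation and $0\ne f\in R_n$, then $c(f)+\bar c(f)\le0$.
\end{lemma}

\begin{proof}
Assume $\alpha\ge\beta$, the other case being symmetric. Let $0,\infty\in\PP^1$ be the points of the twistor line corresponding to the charts at $z$ and $\bar z$. Choose $\ell\in H^0(\cN^*(1))$ equal to $dp$ at $0$. The antipodal map induces a real structure on $\cN$ and a quaternionic one on $\cO(1)$. It thus induces a quaternionic structure on $H^0(\cN^*(1))=\C^2$, and $\ell,\bar\ell$ is a basis. The leading term of $f$ along the twistor line has the form
$$\sum_{i=0}^k g_i\,\ell^{\,i}\,\bar\ell^{\,k-i},\qquad g_i\in H^0(\PP^1,\cO(2n/e-k)).$$
The coordinates $(x,\ell,\bar\ell)$ and $(x,p,s)$, both with weights $(eb,\alpha,\beta)$, define the same monomial valuation. At $\infty$ the roles of $\ell$ and $\bar\ell$ are interchanged. If $g_i\neq0$, we obtain
$$c(f)+\bar c(f)+2nb\le eb\,(\ord_0g_i+\ord_\infty g_i)+k(\alpha+\beta)\le 2nb. \qedhere$$
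\end{proof}

\begin{proposition}\label{bounded}
Let $\delta>0$. Up to isometry, only finitely many $S$ have no short valuation of length less than $\delta$.
\end{proposition}

\begin{proof}
By Lemma \ref{exist}, the log discrepancies over the corresponding twistor spaces are at least $\epsilon=\min(2\delta,\frac12)$. The $\epsilon$-log canonical Fano varieties of a given dimension form a bounded family \cite[Theorem 1.1]{B2}, so the Cartier index of $K_Z$ is bounded. By \cite{K} there is a bounded $I$ such that $IH$ is Cartier and base point free. By Kawamata-Viehweg vanishing, $nH$ has no higher cohomology for $n\ge0$. Castelnuovo-Mumford regularity then gives $R_IR_n=R_{n+I}$ for $n\ge3I$, and $R$ is generated in bounded weight.

The variety $X$ has canonical singularities, so $\omega$ extends to a resolution and $X$ is a conical symplectic variety. By \cite{N} there are, up to $\C^*$-equivariant isomorphism, only finitely many of these with a given dimension and generators of bounded weight. Finally, the K\"ahler-Einstein metric on $Z=\Proj R$ is unique up to automorphisms \cite{BBEGZ}, and it determines $S$ as the universal cover of the unit circle bundle of $K_Z$.
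\end{proof}

\section{Topological invariants}

In this section we assume $r\cdot H^4(S;\Z)=0$. Let $u$ be the generator of $H^2(BU;\Z)$, so that $u$ represents $H$ in $H^2_U(S;\Q)=H^2(Z;\Q)$. For $\gamma\in H^4_U(S;\Z)$ we set $\deg\gamma=\int_Z\gamma u$. The restriction of $\gamma$ to the $U$-orbit $z$ is $\gamma(z)u^2$, where $\gamma(z)\in\Z_{m(z)}$. The following congruence expresses that the linking number of $\gamma$ with a $G$-orbit has denominator dividing $r$.

\begin{proposition}\label{linking}
The number $2r\deg\gamma/v$ is an integer, and for every $z\in Z$
$$2r\deg\gamma/v\equiv r\,\big(\gamma(z)+\gamma(\bar z)\big)\mod m(z).$$
\end{proposition}

\begin{proof}
By the Gysin sequence, $r\gamma=u\cdot c_1(L)$ for a $U$-equivariant complex line bundle $L$ on $S$. The stabilizers act on $L$ over $z$ and $\bar z$ with weights $r\gamma(z)$ and $r\gamma(\bar z)$. Pulling $L$ back by an orbit map $G\to S$ gives a line bundle on $U\backslash G$, whose degree $n$ does not depend on the orbit.

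The class $u^2$ comes from $H^4(BG;\Q)$, and hence from $H^4(O;\Q)$. It is therefore dual to a multiple of a generic twistor line. Comparing with $u$, which has degree $2/e$ on this line, we find
$$en=\frac2v\int_Zc_1(L)\,u^2=\frac{2r\deg\gamma}{v}.$$
Now use the orbit map of a point over $z$. The line bundle on $U\backslash G=S^2$ is then equivariant for the right action of $\Z_{m(z)}$, which is a rotation of weight $e$. Conjugation by $N(U)\setminus U$ inverts $U$, so the weights of the bundle at the two poles are $r\gamma(z)$ and $-r\gamma(\bar z)$. Their difference is congruent to $en$.
\end{proof}

The cone over an irreducible curve $C\subset Z$ has an equivariant fundamental class $[C]\in H^4_U(S;\Z)$. Its degree is $H\cdot C/m_C$, where $m_C$ is the value of $m$ at a general point of $C$.

\begin{corollary}\label{degree}
{\rm(a)} Every irreducible curve satisfies $\deg[C]\ge v/(2r)$.

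{\rm(b)} If $z$ and $z'$ lie on different twistor lines, then $v\,m(z)\,m(z')\le4r$.
\end{corollary}

\begin{proof}
Part (a) is immediate. For (b) let $C$ be the twistor line through $z'$. Then $\deg[C]=2/(e|\Gamma_{z'}|)\le2/m(z')$. Since $C$ misses $z$ and $\bar z$, the positive integer $2r\deg[C]/v$ is divisible by $m(z)$.
\end{proof}

\section{Torus fibrations}

We use the following results from birational geometry.
\begin{itemize}
\item There is an integer $n_0$ such that on every klt Fano threefold $Z$ some $M\in|-n_0K_Z|$ makes $(Z,\frac1{n_0}M)$ log canonical \cite[Theorem 1.1]{B1}. We write $M=\dv f_0$ with $f_0\in R_{2en_0}$.
\item Any finite set of exceptional divisors of log discrepancy less than one over a klt variety can be extracted on a $\Q$-factorial model. On a $\Q$-factorial variety of Fano type, the minimal model program for an effective divisor ends with a model on which that divisor is semiample \cite[Corollaries 1.4.3 and 1.3.2]{BCHM}.
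\item Let $(X',D)$ be log canonical with $D$ reduced. A form which in codimension one has only logarithmic poles along $D$ has at worst logarithmic poles on every log resolution \cite[Theorem 1.5]{GKKP}.
\end{itemize}

Let $\cE$ be a finite nonempty set of short valuations of length less than $1/(4n_0)$, invariant under conjugation, and set
$$A=\{f\in R\mid c(f)\ge0\text{ for all }c\in\cE\}.$$
This is a graded subring, and it contains $f_0$ because $c(f_0)>-1$. It is closed under Poisson brackets, since $\omega^{-1}$ is a logarithmic bivector along each $c$. It is integrally closed in $K$, so its fraction field $K_0$ is algebraically closed in $K$. By Lemma \ref{opposite},
\begin{equation}\label{zero}
c(f)=0\quad\text{for all }c\in\cE\text{ and }0\neq f\in A.
\end{equation}
Let $d$ be the transcendence degree of $K$ over $K_0$, and $\bar K_0$ an algebraic closure of $K_0$.

\begin{theorem}\label{torus}
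The ring $A$ is finitely generated, and $d=1$ or $d=2$. Moreover:
\begin{enumerate}
\item $K\bar K_0=\bar K_0(t_1,\dots,t_d)$, and the elements of $R$ are regular on the torus $T=\Spec\bar K_0[t_i^{\pm1}]$. The group $\Gal(\bar K_0/K_0)$ preserves $T$ and acts on its lattice through a finite group $W\subset\GL_d(\Z)$.
\item On $T$ we have $\theta=\sum\mu_i\dlog t_i$ with algebraically independent $\mu_i\in\bar K_0$. The vector fields $\partial_i=t_i\,\partial/\partial t_i$ satisfy $\iota_{\partial_i}\omega=-d\mu_i$. The extension $K(\mu)/K$ is Galois with group $W$, which acts linearly on the $\mu_i$, and one can choose $t_i\in K(\mu)$.
\item For $\xi\in\Q^d$ let $c_\xi$ be the toric valuation with $c_\xi(t_i)=\xi_i$. Each $c\in\cE$ is the restriction of some $c_\xi$ with $\xi\in\Z^d$ primitive, and then $\rho_c=\sum\xi_i\mu_i$ in the residue field. These $\xi$ positively span $\R^d$.
\item The $\mu_i$ are integral over $A$. A $W$-invariant homogeneous polynomial of degree $l$ in the $\mu_i$ lies in $A_{el}$.
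\end{enumerate}
\end{theorem}

\begin{proof}
We first compactify the fibers of $X\to\Spec A$. Let $\pi:Y\to Z$ be a $\Q$-factorial model extracting exactly the $E_c$ with $c\in\cE$. It is of Fano type. Put $E=\sum E_c$ and
\begin{equation}\label{HY}
H_Y=-\frac{1}{2e}(K_Y+E)=\pi^*H-\sum\frac{a(E_c)}{2e}E_c .
\end{equation}
The order along $E_c$ of $f\in R_n$, viewed as a section of $nH_Y$, is a positive multiple of $c(f)$. Thus $A$ is the section ring of $H_Y$. The $H_Y$-minimal model program gives a birational contraction $Y\dashrightarrow Y'$ such that $H_{Y'}$ is semiample. Hence $A$ is finitely generated and we have a morphism $Y'\to\Proj A$. By \eqref{zero} no $E_c$ is contracted. The divisor $K_Y+E+\frac1{n_0}\dv_Yf_0$ is the pullback of $K_Z+\frac1{n_0}\dv f_0$, so it is log canonical and $\Q$-linearly trivial. The same then holds on $Y'$. In particular $(Y',E')$ is log canonical, where $E'$ is the image of $E$.

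Let $X'$ be the normalization in $K$ of the main component of $Y'\times_{\Proj A}(\Spec A\setminus0)$, and let $D$ be the reduced preimage of $E'$. Then $X'$ is projective over $\Spec A\setminus 0$. The components of $D$ are the valuations in $\cE$, and every other prime divisor of $X'$ is a divisor of $X$. For $f\in A_n$, the open set $\{f\neq0\}\subset X'$ is a free quotient of $\C^*\times\{f=1\}$. The slice $\{f=1\}$ is finite over an open subset of $Y'$, and unramified in codimension one away from $E'$. So $(X',D)$ is log canonical by \cite[Proposition 5.20]{KM}. Moreover $\dv\omega^2=-D$, and by \cite{GKKP}
\begin{equation}\label{log}
\theta\text{ is logarithmic along every divisor over }X'.
\end{equation}

Let $(F',D')$ be the geometric generic fiber of $(X',D)$ over $\Spec A$. By \eqref{zero}, $D'\ne0$ and $d\ge1$. Logarithmic forms on a projective manifold are closed \cite[3.2.14]{D}. Thus \eqref{log} shows that $F'$ is isotropic, and $d\le2$. Dividing $\omega^2$ by a volume form of $K_0$ gives a volume form $\eta$ on $F'$ with divisor $-D'$.

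If $d=1$, it follows that $F'=\PP^1$ and that $D'$ consists of two points, with complement $T$. The Poisson bracket on $K_0$ is degenerate, since the transcendence degree is odd. Hence a nonzero $K_0$-linear combination of the $\cX_f$, $f\in A$, is tangent to $F'$. It is regular and logarithmic along $D'$, and so spans the Lie algebra of $T$.

If $d=2$, the fibers are Lagrangian. The $\cX_f$ with $f\in A$ then span a two-dimensional abelian Lie algebra of vector fields on $F'$, tangent to $D'$ and generically independent. It generates a commutative algebraic group $T$ which acts freely on an open orbit in $F'\setminus D'$. This group is affine, since the elements of $R$ are regular on the orbit and generate its function field. The invariant form $\eta$ has at worst logarithmic poles on every model, because $(F',D')$ is log canonical. Hence $T$ has no additive factor and is a torus.

In both cases $F'$ is a complete toric variety with boundary $D'$, and $\iota_{\partial_i}\omega\in\Omega^1_{\bar K_0/\C}$. This proves (1). By \eqref{log} the restriction of $\theta$ to $T$ is invariant. If $f_l$ is a transcendence basis of $K_0$, we can therefore write
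$$\theta=\sum\mu_i\dlog t_i+\sum h_l\,df_l,\qquad \iota_{\partial_i}\omega=-d\mu_i+\sum(\partial_ih_l)\,df_l ,$$
with $\mu_i\in\bar K_0$. So $\partial_ih_l$ is constant on $T$, and since $h_l$ is rational the constant is zero. Thus $\iota_{\partial_i}\omega=-d\mu_i$, and the $\mu_i$ are algebraically independent. As $\theta$ is Galois invariant, the Galois group acts on the $\mu_i$ through the lattice representation of $W$. By Hilbert's Theorem 90 we can rescale the $t_i$ to lie in $K(\mu)$. This proves (2), and (3) follows by taking residues along $D'$.

For (4), take a valuation of $K_0(\mu)$ over a prime divisor of $\Spec A$, and extend it monomially with $t_i$ of weight zero. Along the extension both $\partial_i$ and, by \eqref{log}, $\theta$ are logarithmic. So $\mu_i=\theta(\partial_i)$ has no pole, and is integral over the normal ring $A$. Finally the $\mu_i$ have weight $e$, by (3) and \eqref{residue}.
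\end{proof}

Put $N=24en_0$.

\begin{proposition}\label{pair}
There are algebraically independent $f,g\in A_N$ with $\{f,g\}=0$. If $d=2$ they can be chosen so that $\mu_1,\mu_2$ are integral over $\C[f,g]$. If $d=1$ one can take $g$ to be a power of $\mu_1$.
\end{proposition}

\begin{proof}
If $d=2$, the order of $W$ divides $24$, and we take suitable powers of the norms of two general linear forms in $\mu_1,\mu_2$.

If $d=1$, then $q=\mu_1^2\in A_{2e}$ Poisson commutes with $A$. Let $c\in\cE$ and put $x'=eb\,x+\beta\,ps$. By Theorem \ref{torus}(3), $q_V$ is the sum of $x'^2$ and terms of weight at least $2eb+1$. Give $(x',p,s)$ the weights $(eb+\frac12,\alpha,\beta)$. The resulting valuation has log discrepancy $2eb+\frac12$, and its value on $q_V$ is $2eb+1$. So $(Z,\dv q)$ is not log canonical, and $\dv f_0\neq n_0\dv q$. The homogeneous elements $f=f_0^{12}$ and $g=q^{12n_0}$ are therefore algebraically independent.
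\end{proof}

Propositions \ref{bounded} and \ref{pair}, with $\cE=\{c,\bar c\}$, prove Theorem \ref{C}.

\smallskip

The rest of the argument takes place on a generic level surface of $f$ and $g$. Let $\Bbbk\subset\bar K_0$ be the algebraic closure of $\C(f,g)$. If $d=2$, then $\Bbbk=\bar K_0$. Let $F$ be the component of the geometric generic fiber of $(f,g):X\to\C^2$ with function field $K\Bbbk$. It is a smooth affine surface over $\Bbbk$, with volume form $\eta=\omega^2/(df\wedge dg)$. Valuations of $K\Bbbk$ are always understood to be trivial on $\Bbbk$. They satisfy $\nu(\eta)=\nu(\omega^2)$.

The map $F\to Z_\Bbbk\setminus\{f=0\}$ is finite, of degree at most $N$ onto its image, and the image lies in a member of $|NH|$. Let $\bar F$ be the normalization in $K\Bbbk$ of the closure of the image, and let $H_F$ be the pullback of $\frac1N\dv f$ to $\bar F$. This divisor is ample and its support is $\bar F\setminus F$. We call its components the \emph{boundary curves}. We have
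\begin{equation}\label{HF}
H_F^2\le N^2v,\qquad \nu(H_F)=\max_h\frac{-\nu(h)}{\wt h},
\end{equation}
where $h$ runs over the homogeneous elements of $R$ of positive weight. The maximum is attained by every $h$ which does not vanish on the center of $\nu$ in $Z$.

\begin{lemma}\label{boundary}
If $r\cdot H^4(S;\Z)=0$, there are at most $2rN^2$ boundary curves. The image $C$ of each of them satisfies $\deg[C]\le N^2v$.
\end{lemma}

\begin{proof}
Let $B$ be a boundary curve with image $C$. The weights of the $h$ which do not vanish on $C$ generate $m_C\Z$. So by \eqref{HF} the coefficient of $B$ in $H_F$ is at least $1/m_C$, and $B$ contributes at least $H\cdot C/m_C=\deg[C]$ to $H_F^2$. Now apply Corollary \ref{degree}(a), which holds over $\Bbbk$ by specialization.
\end{proof}

\section{Isotropy weights}

We now show that the weights of every isotropy group satisfy a linear relation with small coefficients.

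\begin{theorem}\label{weights}
For each $r$ there is a constant $\kappa$ with the following property. If $r\cdot H^4(S;\Z)=0$ and $Z$ has a chart of type $(m,w)$, then $i+jw\equiv0\bmod m$ for some integers $i,j$, not both zero, with $|i|,|j|\le\kappa$.
\end{theorem}

Suppose that this is false. Then there is a sequence of manifolds $S$ and points $z$ for which the shortest nonzero vector of $\Lambda_z^*$ tends to infinity. We suppress the index, and all statements refer to sufficiently late members of the sequence.

The lattices $\Lambda_z$ become dense in $\R^2$. Hence there are short valuations $c_0,\dots,c_3$ at $z$, with lengths tending to zero, whose slopes $\alpha/b\in(0,e)$ are strictly increasing. We apply Section 3 to the set $\cE$ consisting of these and their conjugates. What we prove in the chart at $z$ holds equally in the conjugate chart at $\bar z$.

\begin{lemma}\label{initial}
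We have $d=2$. With respect to the weights $(2,1,1)$ on $(x,p,s)$, the initial forms of $f_V$ and $g_V$ are coprime binary forms $f^0,g^0$ in $x$ and $ps$.
\end{lemma}

\begin{proof}
Let $0\ne h\in A_n$. The value of a short valuation $(b,\alpha)$ on a monomial $y^nx^ip^ks^l$ of $h$ is
$$\big(e(i+l)-n\big)\,b+(k-l)\,\alpha .$$
This linear function belongs to $\Lambda^*_z$ and is nonnegative at $c_0$ and $c_3$. So either it is positive at $c_1$ and $c_2$, or it vanishes identically. The monomials of the second kind add up to $y^nh^0(x,ps)$, where $h^0$ is a binary form of degree $n/e$. By \eqref{zero}, $h^0\ne0$. Thus $h\mapsto h^0$ embeds $A$ in $\C[x,ps]$, and $d=2$.

For $n=N$ the degrees of the monomials of the first kind tend to infinity, since they give nonzero vectors of $\Lambda_z^*$. So $f^0$ and $g^0$ are the initial forms. By Theorem \ref{torus}(3) and Proposition \ref{pair}, the linear forms $eb\,x+\beta\,ps$ belonging to $c_1$ and $c_2$ are integral over $\C[f^0,g^0]$. They are linearly independent, and hence $f^0$ and $g^0$ are coprime.
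\end{proof}

On the exceptional divisor $\PP(2,1,1)$ of the weighted blowup of $V$, the only common zeros of $f^0$ and $g^0$ are $o_p=[0:1:0]$ and $o_s=[0:0:1]$. Therefore $\{f_V=g_V=0\}$ is a curve near the origin, and each of its branches is tangent to the $p$-axis or the $s$-axis. We say that the branch has \emph{type} $p$ or $s$. Since $w\not\equiv e-w \bmod m$, this is unambiguous even if $z=\bar z$.

Call a point of $\bar F$ \emph{special} if it lies over $z$ or $\bar z$. Such points exist, since $c_1$ extends to $K\Bbbk$. A branch of a boundary curve at a special point inherits a type from its image.

\begin{lemma}\label{balanced}
If a boundary curve passes through a special point, then both types occur among its branches at the special points.
\end{lemma}

\begin{proof}
Let $C\subset Z$ be its image. In the preimage of $C$ in $V$, the union of the branches of type $p$ is finite over the $p$-axis. Scaling $x$ and $s$ to zero deforms it equivariantly to a multiple of this axis, whose class is $e(e-w)u^2$. Similarly the branches of type $s$ deform to a multiple of the $s$-axis, whose class is $ew\,u^2$. Let $n_p$ and $n_s$ be these multiplicities, summed over the two charts. They are bounded, since in each chart the intersection number of $f_V$, $g_V$ and $p-s$ is $2(N/e)^2$. By Proposition \ref{linking},
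$$2r\deg[C]/v\equiv re^2n_p+re(n_s-n_p)\,w\mod m.$$
The left hand side is bounded by Lemma \ref{boundary}. Since $\Lambda^*_z$ has no bounded nonzero vector, $n_p=n_s$.
\end{proof}

\begin{lemma}\label{corner}
Every special point $P$ lies on boundary branches of both types, and is the center of a toric valuation.
\end{lemma}

\begin{proof}
Choose a normal formal germ which is finite over $(\bar F,P)$ and lifts to $V$, and let $\widetilde F$ be its normalized strict transform under the weighted blowup. Each exceptional curve $B$ of $\widetilde F$ maps onto a component of the generic member of the pencil spanned by $f^0$ and $g^0$. This is a curve $x=\lambda\,ps$ with $\lambda\in\Bbbk\setminus\C$, and it passes through $o_p$ and $o_s$. The strict transform of $\{f_V=0\}$ is $\Q$-Cartier, passes through $o_p$ and $o_s$, and contains no such curve. Its pullback to $\widetilde F$ therefore has non-exceptional components through points over $o_p$ and over $o_s$. They give boundary branches of both types at $P$.

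The valuation $\nu=\ord_B$ is centered at $P$. Since $\nu(f)=0$, its values on $(y^e,x,p,s)$ are proportional to $(-2,2,1,1)$. The residues of $y^ex$, $y^eps$ and $p/s$ are algebraically independent over $\C$, since $f,g\in\Bbbk$ are independent and $p/s$ is not constant on $B$. Thus $\nu$ is monomial in the chart, and $\nu(\omega^2)=\nu(y^{2e}xps)=0$. But $\eta$ is a constant multiple of $\dlog t_1\wedge\dlog t_2$, and the divisorial valuations with $\nu(\eta)=0$ are the toric ones.
\end{proof}

\begin{lemma}\label{cycle}
The center on $\bar F$ of every nontrivial toric valuation contains a special point, and $W\subset\SL_2(\Z)$.
\end{lemma}

\begin{proof}
Let $\hat F$ be a smooth projective surface which dominates both $\bar F$ and a smooth toric compactification of $T$. The preimage of the toric boundary in $\hat F$ has normal crossings. Its dual graph is a cycle, formed by the toric curves, with trees attached. Since $R$ is regular on $T$, every curve lying over $\bar F\setminus F$ is a vertex of this graph. The fiber of $\hat F\to\bar F$ over a special point is connected. By Lemma \ref{corner} we can assume that it contains a toric curve. It then meets the cycle in an arc.

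Let $B$ be a boundary curve through a special point. Each branch of $B$ at a special point gives an edge at $B$, from which a path inside the fiber leads to the cycle without returning to $B$. By Lemma \ref{balanced} there are at least two such edges. A vertex off the cycle has only one edge with this property. A vertex on the cycle has only two, namely its edges in the cycle. Hence $B$ is toric, and it has exactly two branches at special points, one of each type, corresponding to its two edges in the cycle.

It follows that the boundary branches at a special point $P$ correspond to the two edges of the cycle which leave the arc over $P$. By Lemma \ref{corner} they have different types. So the whole cycle consists alternately of such arcs and such curves $B$, which proves the first claim. Moreover, there is an orientation of the cycle which enters each arc through its edge of type $p$ and leaves through its edge of type $s$. The Galois group commutes with the map $\bar F\to Z$, and so preserves the types. Hence $W$ preserves this orientation of the circle of rays in $\R^2$.
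\end{proof}

\begin{lemma}\label{trivial}
The group $W$ is trivial.
\end{lemma}

\begin{proof}
Since $X\setminus0$ is smooth and simply connected, it suffices by purity to show that $K(\mu)/K$ is unramified over every prime divisor of $X$. Let $\nu$ be a normalized valuation over such a divisor, and suppose that its inertia group is generated by an element $\sigma$ of order $l>1$. Then $\nu(\omega^2)=l$.

By Lemma \ref{cycle}, $\sigma$ has eigenvectors $\mu_\pm$ in the span of $\mu_1,\mu_2$, with eigenvalues $\zeta^{\pm1}\neq1$. They are integral over $R$ and $\sigma$ acts trivially on the residue field, so $\nu(\mu_\pm)>0$. Their product is $\sigma$-invariant, and hence $\nu(\mu_+\mu_-)\ge l$. By Theorem \ref{torus}(2), $\omega^2$ is a constant multiple of
$$\mu_+\mu_-\cdot\dlog\mu_+\wedge\dlog\mu_-\wedge\dlog t_1\wedge\dlog t_2 .$$
So the wedge product has order zero, and its four factors are a basis of the logarithmic cotangent space at $\nu$. The inertia group acts trivially on this space. But modulo $\dlog\mu_\pm$, the element $\sigma$ acts on the $\dlog t_i$ by its matrix in $\GL_2(\Z)$, which is not the identity.
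\end{proof}

We can now finish the proof of Theorem \ref{weights}. Since $W$ is trivial, $\mu_1,\mu_2\in R_e$. Their Hamiltonian vector fields $\pm\partial_i$ therefore preserve each $R_n$, and $R_n$ is spanned by multiples of characters of $T$. Choose two such elements of positive weight, with characters $\chi$ and $\chi'$, which do not vanish at $z$ and at $\bar z$ respectively. By Lemma \ref{cycle} and \eqref{HF}, every nonzero $\xi\in\Z^2$ satisfies $\langle\chi,\xi\rangle<0$ or $\langle\chi',\xi\rangle<0$. This is impossible, since two open rational half planes cannot cover $\Z^2\setminus0$. \qed

\section{Volume estimates}

Suppose that Theorem \ref{A} fails for some $r$. By Proposition \ref{bounded} there is a sequence of manifolds $S$ with $r\cdot H^4(S;\Z)=0$, and short valuations $c$ at points $z$ whose lengths $b$ tend to zero. We apply Section 3 with $\cE=\{c,\bar c\}$, and pass to subsequences when necessary.

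\begin{proposition}\label{lower}
The ratio $v/b$ is bounded away from zero.
\end{proposition}

\begin{proof}
Assume that $v/b\to0$. We first construct pairwise non-proportional valuations $\nu_\tau$ of $K\Bbbk$, for $\tau\in\Q_{\ge0}$, such that for each fixed $\tau$
\begin{equation}\label{family}
\nu_\tau(\eta)\le0\qquad\text{and}\qquad\nu_\tau(H_F)\to0 .
\end{equation}
If $d=2$, choose independent $\xi_1,\xi_2$ as in Theorem \ref{torus}(3), and set $\nu_\tau=c_{\xi_1+\tau\xi_2}$. Then $\nu_\tau(\eta)=0$. Since $R$ consists of Laurent polynomials, \eqref{HF} gives $\nu_\tau(H_F)\le(1+\tau)b$.

Let $d=1$. Then $K_0\Bbbk$ is the function field of a smooth projective curve $\Sigma$ over $\Bbbk$, and $K\Bbbk=\Bbbk(\Sigma)(t)$ with $t=t_1$. Let $R_{\le n}\subset K\Bbbk$ be the $\Bbbk$-span of $R_0,\dots,R_n$. The field $\partial=t\,\partial/\partial t$ is a $\Bbbk$-multiple of $\cX_g$. The field $\cX_f$ preserves $\Bbbk(\Sigma)$, and is nonzero on it since $f$ and $g$ are independent. Both $\partial$ and $\cX_f$ map $R_{\le n}$ into $R_{\le n+N}$.

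Choose a homogeneous $h\in A$ which is not constant on $\Sigma$, a pole $o$ of $h$, and a local parameter $\varpi$ at $o$. On a resolution of $\bar F$ which maps to $\Sigma$, let $\Phi$ be the fiber over $o$, and let $\lambda$ be the largest number for which $H_F-\lambda\Phi$ is effective. The horizontal part of $H_F$ consists of the sections $t=0$ and $t=\infty$, each with coefficient $b$. Since $H_F$ is nef,
$$N^2v\ge H_F^2\ge\lambda\,H_F\cdot\Phi=2b\lambda ,$$
and hence $\lambda\to0$. Some component of $\Phi$ defines a valuation $\nu$, normalized by $\nu(\varpi)=1$, with $\nu(H_F)=\lambda$. Thus $\nu\ge-\lambda n$ on $R_{\le n}$. We define
$$\nu_\tau\Big(\sum h_it^i\Big)=\min_i\big(\ord_oh_i+i(\lceil\nu(t)\rceil+\tau)\big),\qquad h_i\in\Bbbk(\Sigma).$$

If $\cX_f(\varpi)/\varpi$ had a pole at $o$, then $\cX_f^{\,l}h\in R_{\le\wt h+lN}$ would have a pole of order at least $l$ for every $l$. This would force $\lambda\ge1/N$, so there is no such pole. Since $\eta(\cX_f,\cX_g)$ is constant, $\eta$ is a constant multiple of $\dlog t\wedge d\varpi/\cX_f(\varpi)$. It follows that $\nu_\tau(\eta)\le0$.

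An element of $R_{\le n}$ has the form $\sum_{|i|\le nb}h_it^i$. Each term is obtained from the sum by applying a polynomial in $\partial$ of degree at most $2nb$. Therefore $\nu(h_it^i)\ge-\lambda n(1+2bN)$, and
$$\nu_\tau(H_F)\le\lambda(1+2bN)+(1+\tau)b .$$
This proves \eqref{family} in both cases.

Since $\nu_\tau(\eta)\le0$, no $\nu_\tau$ has a center on $F$. By Lemma \ref{boundary}, at most $2rN^2$ of them are curves on $\bar F$. If an interval of values of $\tau$ contains none of these, the corresponding valuations are all centered at one point of $\bar F$. Indeed, on a suitable model any two of them are joined by a chain of curves $\nu_\tau$ from this interval, and all these curves are contracted. So there are $13$ consecutive bounded integers $\tau$ for which the $\nu_\tau$ have a common center. Let $z'\in Z$ be a closed point in the closure of its image.

The restriction of such a $\nu_\tau$ to $\C(Z)$ is a positive integer multiple of $\ord_{E_\tau}$, for a divisor $E_\tau$ over $Z$. If $h\in R_n$ does not vanish at $z'$, then $(\omega^2)^{\otimes n}$ is the product of $h^{2e}(\dlog h)^{\otimes n}$ and a local generator of $nK_Z$. Hence
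$$a(E_\tau)\le\nu_\tau(\eta)+2e\,\nu_\tau(H_F),$$
and $a(E_\tau)\to0$.

We claim that these $13$ divisors are not all equal. The group $\C^*$ permutes a countable set of valuations of $K$ containing $\nu_\tau|_K$. For $d=2$ it consists of the restrictions of the toric valuations. For $d=1$ it consists of the restrictions of the divisorial valuations which are monomial in $t$ and lie over a pole of $A$ on $\Sigma$. So $\nu_\tau|_K$ has infinite stabilizer, and is therefore $\C^*$-invariant. As it vanishes on $f$, it is determined by its restriction to $\C(Z)$. Thus $E_\tau=E_{\tau'}$ only if $\nu_\tau$ and $\nu_{\tau'}$ are Galois conjugate over $K$, up to scale. For $d=2$ an orbit has at most $|W|\le12$ elements. For $d=1$ the stabilizer of $o$ acts on the weight of $t$ by isometries of the line with finite orbits, so an orbit contains at most two of the $\nu_\tau$. This proves the claim.

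By Lemma \ref{exist}, $\Lambda_{z'}$ now contains two linearly independent vectors which tend to zero. The bounded nonzero vector of $\Lambda^*_{z'}$ given by Theorem \ref{weights} pairs integrally with both, and hence annihilates both. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let the chart at $z$ have type $(m,w)$. Since $b\ge1/m$, we have $m\to\infty$, and by Proposition \ref{lower} the product $vm$ is bounded away from zero. By Corollary \ref{degree}(b), $m(z')$ is bounded for all $z'$ off the twistor line through $z$. In particular the center of $E_c$ is not a curve, so $\alpha,\beta>0$.

The finite group $\Gamma_z\subset G$ contains $\Z_m$, so for large $m$ it is cyclic, dihedral or binary dihedral. If $k\in\{1,2\}$ is the number of points in $\{z,\bar z\}$, then $|\Gamma_z|=2m/k$, and all other points on this twistor line have $m(z')\le4$. So $H$ has bounded Cartier index away from $z$ and $\bar z$.

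Let $Y\to Z$ be the weighted blowup of these $k$ points with weights $(eb,\alpha,\beta)$, and define $H_Y$ as in \eqref{HY}. The vector given by Theorem \ref{weights} annihilates $(b,\alpha)$, so we can write it as $(-n,j)$ with $n,j$ positive and bounded. Thus $\alpha=nb/j$ and $\beta=(ej-n)b/j$. The monomials
$$y^ex,\qquad y^np^j,\qquad y^{ej-n}s^j$$
are $\Z_m$-invariant and have $c=0$. They are local sections of bounded multiples of $H_Y$ with no common zero on $E_c$. So $H_Y$ has bounded Cartier index, and the denominator of
$$H_Y^3=v-k\,\frac{b^3}{m\cdot eb\cdot\alpha\cdot\beta}$$
is bounded. The first term tends to zero by \eqref{bishop}. So does the second, since $b/\alpha$ and $b/\beta$ are bounded. Hence eventually $H_Y^3=0$. Since $\alpha+\beta=eb$, this gives
$$e^3v=\frac km\cdot\frac{(\alpha+\beta)^2}{\alpha\beta}\ge\frac{4k}{m}=\frac8{|\Gamma_z|}.$$
So equality holds in \eqref{bishop}, and $G$ acts freely. This contradicts $m\to\infty$.
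\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
A closed 3-Sasakian 7-manifold $M$ has finite fundamental group by Myers' theorem. Its universal cover $S$ has finite $H^4$ by \cite{GS}, and this group depends only on the homotopy type of $M$. By Theorem \ref{A} there are finitely many possibilities for $S$. The isometry group of each is a compact Lie group, and so has only finitely many conjugacy classes of subgroups of order $|\pi_1(M)|$.
\end{proof}

\section{Examples}

The following examples show that neither hypothesis of Theorem \ref{A} can be dropped.

\medskip

\noindent(1) The torsion in $H^4$.

\smallskip

The manifolds $P_k$ of \cite{GWZ} are 2-connected with $H^4(P_k;\Z)=\Z_k$. So there are infinitely many 3-Sasakian rational homology 7-spheres with $\pi_1=\pi_2=0$, and the bound on $r$ cannot be replaced by a bound on Betti numbers. The Eschenburg spaces $E_{a,b,c}$, for which $H^4$ is cyclic of order $ab+ac+bc$, show the same for $b_2=1$.

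\medskip

\noindent(2) The fundamental group.

\smallskip

Let $m\equiv1\bmod4$ be prime, choose $q$ with $q^2\equiv-1\bmod m$, and set
$$\Pi_m=\langle\,\sigma,\tau\mid\sigma^m=\tau^8=1,\ \tau\sigma\tau^{-1}=\sigma^q\,\rangle .$$
The subgroup generated by $\sigma$ and $\tau^2$ has index two and is binary dihedral. Inducing its embedding in $\Sp(1)$ gives $\Pi_m\subset\Sp(2)$. This subgroup acts freely on $S^7$ and contains every element of prime order, so $\Pi_m$ acts freely as well. The quotient is a 3-Sasakian manifold. Since $\tau$ acts on $H^4(\Z_m;\Z)=\Z_m$ by $q^2=-1$,
$$H^4(S^7/\Pi_m;\Z)=H^4(\Pi_m;\Z)=\Z_8$$
for all $m$. So Theorem \ref{A} fails for manifolds which are not simply connected. The essential use of simple connectivity is in Lemma \ref{trivial}.

\medskip

Our proof gives no explicit bound for the number of metrics in Theorem \ref{B}. We do not know whether this number is bounded independently of the manifold, or whether Theorem \ref{B} holds in dimensions above seven.

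\end{document}
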